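# $L^2$-torsion and measure equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L^2$-torsion scales by the index under measure equivalence, as conjectured by Lück, Sauer and Wegner. We assume only the determinant hypothesis under which they treated uniform couplings. This hypothesis holds for all sofic equivalence relations, and no integrability condition is needed. There are four applications.

- The volume of a hyperbolic 3-manifold is an invariant of orbit equivalence and of group measure space factors.
- The $L^2$-torsion of finite-volume locally symmetric spaces of noncompact type and positive fundamental rank is proportional to the volume.
- Sofic groups of type F with an infinite amenable normal subgroup have vanishing $L^2$-torsion.
- For $L^2$-acyclic closed aspherical manifolds with residually finite fundamental group, stable integral simplicial volume bounds $L^2$-torsion.

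## 1. Introduction

A group $G$ is of *type F* if it has a finite classifying space. It is *$L^2$-acyclic* if all its $L^2$-Betti numbers vanish. The $L^2$-torsion of such a group is
$$\rho^{(2)}(G)=\sum_n(-1)^{n+1}\log\det(\partial_n),$$
where the $\partial_n$ are the cellular differentials of the universal cover and $\det$ is the Fuglede–Kadison determinant, taken on the complement of the kernel.

Gaboriau [Ga] proved that measure equivalent groups have proportional $L^2$-Betti numbers. Lück asked whether the same holds for $L^2$-torsion [Lü, Question 7.35], and Lück, Sauer and Wegner conjectured that it does [LSW, Conjecture 1.2]. They proved this for *uniform* measure equivalence, under the hypothesis (Det) below. The general case is still recorded as unknown in [LLMSU].

The obstacle is that a general coupling produces unbounded chain maps, whose determinants need not exist. The determinant is also not continuous under approximation; see [LSW] and the recent counterexample [Ka2].

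### The determinant hypothesis

All actions on probability spaces are measure preserving (p.m.p.), and "free" means essentially free. For a countable p.m.p. equivalence relation $\mathcal R$, let $\mathbb Z\mathcal R$ be the ring of bounded Borel functions $\mathcal R\to\mathbb Z$ with a uniformly bounded number of nonzero entries in each row and column. The measure-theoretic determinant conjecture of [LSW] for $\mathcal R$ is:

> **(Det)** Every finite matrix over $\mathbb Z\mathcal R$ has determinant at least $1$.

A free action satisfies (Det) if its orbit relation does. The acting group then has semi-integral determinant in the sense of [We], the usual assumption under which $L^2$-torsion is well defined. We use two known facts.

- **(K1)** Sofic relations satisfy (Det). Free actions of free groups are sofic, and so are Bernoulli shifts of infinite sofic groups, with any base [EL], [Pă, §2].
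- **(K2)** If $N\lhd G$ has amenable quotient and a free $G$-action satisfies (Det) when restricted to $N$, then it satisfies (Det) [LSW, Theorem 3.1(3)].

### Results

**Theorem A.** *Let $G$ and $H$ be $L^2$-acyclic groups of type F with free p.m.p. actions on $(X,\mu)$ and $(Y,\nu)$. Let $U\subset X$ and $V\subset Y$ be Borel sets meeting almost every orbit. Suppose that the orbit relations restricted to $U$ and $V$, with normalized measures, are isomorphic. If one of the actions satisfies (Det), then*
$$\frac{\rho^{(2)}(G)}{\mu(U)}=\frac{\rho^{(2)}(H)}{\nu(V)}.$$

A measure equivalence of index $c$ gives such actions with $c=\mu(U)/\nu(V)$ [Fu, Theorem 3.3], [LSW, §2.1]. So Theorem A removes uniformity from the main theorem of [LSW]. By (K1) and (K2), it is unconditional if $G$ is virtually free-by-cyclic or virtually surface-by-cyclic.

**Corollary B.** *Let $M$ and $N$ be complete hyperbolic 3-manifolds of finite volume.*

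1. *Every measure equivalence between $\pi_1M$ and $\pi_1N$ has index $\operatorname{vol}M/\operatorname{vol}N$. In particular, if these groups have orbit equivalent free p.m.p. actions, then $\operatorname{vol}M=\operatorname{vol}N$.*
2. *For free ergodic p.m.p. actions, an isomorphism $L^\infty(X)\rtimes\pi_1M\cong(L^\infty(Y)\rtimes\pi_1N)^t$ implies $\operatorname{vol}N=t\operatorname{vol}M$. In particular, all these $\mathrm{II}_1$ factors have trivial fundamental group.*

Rigidity for these groups was known for integrable couplings [BFS]. Their $L^2$-Betti numbers all vanish and give no information about the index.

The next theorem needs no hypothesis on a coupling. For a symmetric space $\mathcal X=\mathbf G/\mathbf K$ of noncompact type, put $\delta(\mathcal X)=\operatorname{rank}_{\mathbb C}\mathbf G-\operatorname{rank}_{\mathbb C}\mathbf K$. Let $t(\mathcal X)$ be its analytic $L^2$-torsion per unit volume. Olbrich [Ol] computed $t(\mathcal X)$ and showed that it is nonzero exactly when $\delta(\mathcal X)=1$.

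**Theorem C.**

1. *Let a second countable locally compact group $\mathbf G$ act continuously, properly and cocompactly by isometries on a proper CAT(0) space. Let $\Gamma,\Lambda<\mathbf G$ be sofic lattices of type F, with $\Gamma$ $L^2$-acyclic. Then $\Lambda$ is $L^2$-acyclic and*
$$\rho^{(2)}(\Gamma)/\operatorname{covol}(\Gamma)=\rho^{(2)}(\Lambda)/\operatorname{covol}(\Lambda).$$
2. *If $\delta(\mathcal X)>0$, every torsion-free lattice $\Gamma<\operatorname{Isom}(\mathcal X)$ satisfies $\rho^{(2)}(\Gamma)=t(\mathcal X)\operatorname{vol}(\Gamma\backslash\mathcal X)$.*

For nonuniform lattices, part 2 was known for real hyperbolic spaces [LS] and for even $\delta$ [Ka1]. It shows, for example, that a torsion-free finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, has nonzero $L^2$-torsion if and only if $n\in\{3,4\}$.

Wegner [We] proved that $\rho^{(2)}(G)=0$ if $G$ has semi-integral determinant and a nontrivial *elementary* amenable subnormal subgroup. He raised the question of the amenable case. Li and Thom [LT] settled it when $G$ itself is amenable. The case of an amenable normal subgroup is listed as open in [KKL].

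**Theorem D.** *Let $G$ be a group of type F that is sofic or, more generally, has some free action satisfying (Det). Suppose there is a contractible countable $G$-CW complex all of whose cell stabilizers are infinite and amenable. Then $G$ is $L^2$-acyclic and $\rho^{(2)}(G)=0$. This applies whenever $G$ has an infinite amenable subgroup that is normal, subnormal or commensurated.*

Wegner's motivation was Lück's conjecture that closed aspherical manifolds with zero simplicial volume have zero $L^2$-torsion. We prove an integral version. For a p.m.p. action of $\pi_1M$ on $X$, let $\|M\|^X$ be the infimum of the $\ell^1$-norms of fundamental cycles with twisted coefficients in $L^\infty(X,\mathbb Z)$. Let $\|M\|_{\mathbb Z}^\infty$ be the stable integral simplicial volume; see [FLPS] for both.

**Theorem E.** *Let $M$ be a closed connected oriented aspherical smooth $m$-manifold with $L^2$-acyclic fundamental group $G$. For every free action $G\curvearrowright X$ satisfying (Det),*
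$$|\rho^{(2)}(G)|\le 2^m\log(m+1)\,\|M\|^X .$$
*If $G$ is residually finite, then $|\rho^{(2)}(G)|\le2^m\log(m+1)\|M\|^\infty_{\mathbb Z}$.*

In particular, if $G$ is sofic, the $L^2$-torsion vanishes when $M$ has zero minimal volume (Corollary 8.1).

We do not remove (Det) from Theorem A. It is a real hypothesis, since a counterexample to the determinant conjecture for general groups has been announced [OAI]. The hypothesis in Theorem D is formally stronger than semi-integral determinant. We do not settle Lück's conjecture for real simplicial volume.

### Method

We never take the determinant of an unbounded chain equivalence. Instead we attach a nonnegative *height* to subspaces defined by integer equations. It replaces the logarithmic covolume of the lattice of integer points, the classical height of a rational subspace.

We then truncate the chain equivalence one degree at a time and follow the heights of the resulting fibre products. Each truncation is chosen after the previous one has been fixed, so only *upper* semicontinuity of the determinant is needed. The heights telescope to an inequality between the two torsions, and symmetry gives equality. The order of choices is modelled on the Kolmogorov–Sinai theorem, as suggested by the relation between torsion and entropy in [LT].

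## 2. Measured chain complexes

Fix a countable p.m.p. equivalence relation $\mathcal R$ on a standard probability space $(X,\mu)$. Invariant null sets are discarded without comment. The framework of this section follows [FM] and [Ga].

### 2.1. Cell spaces and maps

A *cell space* is a standard Borel space $S$ with a countable-to-one Borel map to $X$. Integrating the cardinalities of the fibres defines a measure $|\cdot|$ on $S$. Two cells are related if their images in $X$ are related. This is a measure-preserving countable equivalence relation on $S$. For an $\mathcal R$-class $O$, let $S_O$ be the set of cells over $O$.

A *map* $a:S\to S'$ is a Borel family of homomorphisms $\mathbb Z[S_O]\to\mathbb Z[S'_O]$. Equivalently, it is a Borel integer matrix $a(s',s)$ on related pairs with finitely many nonzero entries in each column. It is *bounded* if $|S|,|S'|<\infty$ and the $\ell^1$-norms of its rows and columns are uniformly bounded. We identify a Borel subset $p\subset S$ with the corresponding coordinate projection.

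If $|S|<\infty$, then
$$\ell^2S=\int_X^\oplus\ell^2(S_{[x]})\,d\mu(x)$$
is a Hilbert module of dimension $|S|$ over the von Neumann algebra of $\mathcal R$. Its endomorphism algebra is the von Neumann algebra of the relation on $S$, with finite trace $\tau(a)=\int_Sa(s,s)\,ds$.

*Subspace* will mean closed submodule, and *operator* will mean bounded module homomorphism. Bounded maps induce operators. Put $\operatorname{rk}T=\dim\overline{\operatorname{im}T}$. The rank–nullity formula holds, and it gives
$$\dim(V\cap\ell^2p)\ge\dim V-|S\setminus p|\qquad(V\subset\ell^2S).\tag{2.1}$$

**Lemma 2.1.** *Let $|S|<\infty$, let $a:S\to S'$ be a map, and let $S'_k\uparrow S'$ be sets of finite measure. There are sets $q_k\uparrow S$ such that $a$ restricts to a bounded map $q_k\to S'_k$.*

*Proof.* By [FM], the relation on $S\sqcup S'$ is generated by a countable group $\{\gamma_1,\gamma_2,\dots\}$. Let $q_k$ consist of those $s$ whose column is supported in $\{\gamma_1s,\dots,\gamma_ks\}\cap S'_k$ and has entries of absolute value at most $k$. The rows and columns of the restriction have $\ell^1$-norm at most $k^2$. ∎

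Taking intersections, we can apply this lemma to finitely many maps at once.

**Lemma 2.2.** *Let $a:S\to S'$ and $b:S\to S''$ be bounded maps with $b=wa$ for some map $w$. Then $\ker a\subset\ker b$ in $\ell^2S$.*

*Proof.* Choose $S'_k\uparrow S'$ on which $w$ is bounded, and then $q_k$ as in Lemma 2.1. On $\ell^2q_k$, the identity $b=wa$ is an identity of operators. By (2.1), the union of the spaces $\ker a\cap\ell^2q_k$ is dense in $\ker a$. ∎

### 2.2. Determinants

For an operator $T$, let $\nu_T$ be the spectral measure of $|T|$ with respect to $\tau$, and put
$$\mathsf L(T)=\log\det T=\int_{(0,\infty)}\log\lambda\,d\nu_T(\lambda)\in[-\infty,\infty).$$
This is unchanged if we restrict the domain to $(\ker T)^\perp$ or the target to $\overline{\operatorname{im}T}$. The next two rules are [Lü, Theorem 3.14(1),(2)]. They hold over any finite von Neumann algebra; compare [LSW, §2.3].

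**(L1)** If $B$ is injective on $W=\overline{\operatorname{im}A}$, then $\mathsf L(BA)=\mathsf L(B|W)+\mathsf L(A)$.

**(L2)** If $A$ has dense image and $D$ is injective, then $\mathsf L\begin{pmatrix}A&B\\0&D\end{pmatrix}=\mathsf L(A)+\mathsf L(D)$.

We need three further facts.

**(L3)** We have $\mathsf L(T)\le\operatorname{rk}T\cdot\log^+\|T\|$. If $T$ is injective on $V$ and $V'\subset V$, then
$$\mathsf L(T|V)\le\mathsf L(T|V')+(\dim V-\dim V')\log^+\|T\|.$$

The first assertion is immediate. For the second, a dimension count shows that $V'$ is the full preimage in $V$ of $\overline{TV'}$. Apply (L2) to these two subspaces and their complements.

**(L4)** We have $\limsup_k\mathsf L(T_k)\le\mathsf L(T)$ in each of the following cases:

- (a) $T$ is defined on $V$, and $T_k=T|V_k$ with $\dim V_k\to\dim V$;
- (b) $T_k\to T$ in norm, and $\operatorname{rk}T_k=\operatorname{rk}T$.

Indeed, monotone convergence gives
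$$2\mathsf L(T)=\inf_{0<\theta<1}\big[\tau\log(1+\theta^{-1}TT^*)+\operatorname{rk}T\cdot\log\theta\big].$$
In (a), $T_kT_k^*\le TT^*$ and $\operatorname{rk}T_k\to\operatorname{rk}T$. In (b), the bracket converges for each $\theta$.

**(L5)** Let $A:W\to Z$ and $B:W'\to Z$ satisfy $A(W)\subset\overline{\operatorname{im}B}$. Put $K=\{(w,w'):Aw=Bw'\}$. Then the projection $\pi:K\to W$ has dense image, and
$$\mathsf L\big((A,-B)\big)+\mathsf L(\pi)=\mathsf L(B).$$

To see this, assume $Z=\overline{\operatorname{im}B}$. Then $\dim K=\dim W+\dim\ker B$ and $\ker\pi=\ker B$, so $\pi$ has dense image. Now apply (L2) twice to the operator $(w,w')\mapsto(w,Aw-Bw')$. Using that it sends $W'$ to $Z$ gives the right side. Using that it sends $K$ to $W$ gives the left side.

If $\mathcal R$ satisfies (Det), then
$$\mathsf L(a)\ge0\quad\text{for every bounded map }a.\tag{2.2}$$
Indeed, cell spaces embed in $X\times\mathbb N$ over $X$ by the Lusin–Novikov theorem. By Lemma 2.1, the restrictions of $a$ to a suitable exhaustion of its domain are finite matrices over $\mathbb Z\mathcal R$. Now use (L4a).

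### 2.3. Complexes

A *complex* $E$ consists of cell spaces $E_n$, empty for $n<0$, and maps $\partial_n:E_n\to E_{n-1}$ with $\partial^2=0$. It is *bounded* if all $\partial_n$ are bounded and $E_n$ is empty for large $n$. **Chain maps and homotopies are not required to be bounded.**

For bounded $E$, put $Z_n(E)=\ker\partial_n\subset\ell^2E_n$. Call $E$ *$L^2$-acyclic* if $Z_n(E)=\overline{\operatorname{im}\partial_{n+1}}$ for all $n$. Under (Det), its torsion
$$\rho(E)=\sum_n(-1)^{n+1}\mathsf L(\partial_n)$$
is a real number.

An *augmentation* is a Borel function $E_0\to\mathbb Z$ whose linear extension vanishes on boundaries. An augmented complex is a *resolution* if $\mathbb Z[E_{*,O}]\to\mathbb Z\to0$ is exact for almost every class $O$.

**Lemma 2.3.** *If $E$ is augmented and $F$ is a resolution, there is an augmentation-preserving chain map $E\to F$, unique up to homotopy. In particular, any two resolutions are homotopy equivalent.*

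*Proof.* The usual inductive construction chooses, for each cell $s$, a finite chain with prescribed boundary or augmentation. Such a chain exists by exactness. Using the group in the proof of Lemma 2.1, enumerate the finite chains related to $s$ and take the first solution. This choice is Borel. ∎

Suppose now that $\mathcal R$ comes from a free action of $G$. Let $\Sigma\to X$ be a countable-to-one Borel $G$-map with fibres $\Sigma_x$, and let $S\subset\Sigma$ be a Borel fundamental domain. Then $S$ is a cell space, and translation identifies $S_{Gx}$ with $\Sigma_x$. Maps between such cell spaces are the same as equivariant Borel families of homomorphisms $\mathbb Z[\Sigma_x]\to\mathbb Z[\Sigma'_x]$.

In particular, a finite based free $\mathbb ZG$-resolution of $\mathbb Z$, viewed as a constant family, gives a bounded resolution. The numbers $\tau((\partial^*\partial)^k)$ are the usual von Neumann traces over $G$. Hence its spectral measures, $L^2$-Betti numbers and torsion are the usual ones.

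## 3. Heights

In Sections 3 and 4 we assume that $\mathcal R$ satisfies (Det). All cell spaces in these two sections have finite measure.

**Lemma 3.1.** *Let $V\subset\ell^2S$ be a subspace and $0<\delta<1$. There is a coordinate projection $e\subset S$ that is injective on $V$ and satisfies $(1-\delta)|e|\le\dim V$.*

*Proof.* Consider the sets $e$ with $\operatorname{rk}(e|V)\ge(1-\delta)|e|$. This family is closed under increasing unions, so it has a maximal member $e$ modulo null sets. It suffices to show that $V'=V\cap\ker e$ is zero.

Suppose not, and let $v$ be the projection onto $V'$. Its diagonal $a(s)=v(s,s)$ is nonnegative, vanishes on $e$, and has positive integral. Choose $c>0$ such that $e_0=\{a\ge c\}$ has positive measure.

For a finite partition $e_0=e_1\sqcup\dots\sqcup e_l$, put $x=\sum_{i=1}^le_ive_i$. Along a refining sequence of partitions that separates points, $x\to ae_0$ in the trace 2-norm, by dominated convergence for the matrix entries. Choose the partition so that $\|x-ae_0\|_2^2\le\delta c^2|e_0|$. The kernel projection $k\le e_0$ of $x$ then satisfies
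$$c^2\tau(k)\le\|ak\|_2^2=\|(ae_0-x)k\|_2^2\le\delta c^2|e_0|.$$
Thus $\sum_i\operatorname{rk}(e_ive_i)\ge(1-\delta)|e_0|$. So some $e_i$ of positive measure satisfies $\operatorname{rk}(e_i|V')\ge(1-\delta)|e_i|$. Since
$$\operatorname{rk}\big((e+e_i)|V\big)=\operatorname{rk}(e|V)+\operatorname{rk}(e_i|V'),$$
this contradicts maximality. ∎

The next proposition strengthens (Det) to equations imposed one after another.

**Proposition 3.2.** *Let $T_j:S\to S_j$, $0\le j\le m$, be bounded maps. Put $V_0=\ell^2S$ and $V_{j+1}=V_j\cap\ker T_j$. Then*
$$\sum_{j=0}^m\mathsf L(T_j|V_j)\ge0.$$

*Proof.* Appending the identity map does not change the sum, so assume $V_{m+1}=0$. Put $H_j=V_j\ominus V_{j+1}$, $r_j=\dim H_j$ and $A_j=T_j|H_j$. Each $A_j$ is injective, and $T_j$ vanishes on $H_i$ for $i>j$.

For $0<t<1$, let $T(t)=(t^jT_j)_j:\ell^2S\to\bigoplus_j\ell^2S_j$. We claim that
$$\mathsf L(T(t))\ge\sum_jjr_j\log t.\tag{3.1}$$
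By Lemma 3.1, choose $e_j\subset S_j$ injective on $\overline{\operatorname{im}A_j}$ with $|e_j|\le r_j/(1-\delta)$. The bounded map $T'=(e_jT_j)_j$ is triangular with injective diagonal blocks, so it is injective.

Put $e=\bigoplus_je_j$, and let $\Delta$ act on $\ell^2e_j$ as multiplication by $t^j$. Then $eT(t)=\Delta T'$ is injective. By a dimension count, $e$ is injective on $\overline{\operatorname{im}T(t)}$. Both $e$ and $\Delta$ are contractions, so (L1), (L3) and (2.2) give
$$\mathsf L(T(t))\ge\mathsf L(\Delta T')=\mathsf L(T')+\mathsf L\big(\Delta|\overline{\operatorname{im}T'}\big)\ge\mathsf L(\Delta)\ge\frac1{1-\delta}\sum_jjr_j\log t.$$
Letting $\delta\to0$ proves (3.1).

Let $J_t$ act on $H_i$ as multiplication by $t^{-i}$. By (3.1) and (L1), $\mathsf L(T(t)J_t)\ge0$. The nonzero blocks of $T(t)J_t$ are $t^{j-i}T_j|H_i$ with $i\le j$. Hence $T(t)J_t\to\bigoplus_jA_j$ in norm as $t\to0$. All these operators are injective, so (L4b) gives $\sum_j\mathsf L(A_j)\ge0$. ∎

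**Definition 3.3.** A *presentation* of a subspace $V\subset\ell^2S$ consists of an auxiliary cell space $S'$ and bounded maps $T_0,\dots,T_m$ defined on $S\sqcup S'$, with $\bigcap_j\ker T_j=V\oplus0$. Call $V$ *rational* if it has a presentation. Its *height* $\eta(V)$ is the infimum, over all presentations, of the sums in Proposition 3.2.

By that proposition, $0\le\eta(V)<\infty$. Also $\eta(0)=\eta(\ell^2S)=0$.

The height does not depend on the ambient cell space. Extra coordinates can be regarded as auxiliary, and they can be set to zero by a coordinate projection at no cost.

Extending the maps of a presentation by zero, or appending a bounded map $T$ to it, gives
$$\eta(V\oplus\ell^2S')\le\eta(V),\qquad \eta(V\cap\ker T)\le\eta(V)+\mathsf L(T|V).\tag{3.2}$$
In particular, $\mathsf L(T|V)$ is finite when $V$ is rational. Taking for $T$ the contraction $1-p$ gives
$$\eta(V\cap\ell^2p)\le\eta(V).\tag{3.3}$$

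For a rational subspace $K\subset\ell^2S\oplus\ell^2S'$, we write $\pi$ for the projection to the first summand and put
$$\Phi(K)=\eta(K)+\mathsf L(\pi|K).$$

## 4. Invariance under unbounded homotopy equivalence

**Definition 4.1.** A *filling datum* in degree $n$ for a bounded complex $E$ consists of:

- a subset $p\subset E_n$ and a bounded map $d:Q\to P$ of cell spaces;
- bounded maps $f:p\to P$ and $h:p\to E_{n+1}$;
- a map $g:Q\to E_{n+1}$, and sets $q_k\uparrow Q$ on which $g$ is bounded.

With $W=Z_n(E)\cap\ell^2p$, we require:

- **(F1)** $f(W)\subset\overline{\operatorname{im}d}$;
- **(F2)** if $z\in W$, $y\in\ell^2q_k$ and $fz=dy$, then $z=\partial(hz+gy)$.

The *defect* of the datum is $|E_n\setminus p|$, and its *weight* is $\mathsf L(d)$. We associate with it the rational subspaces
$$K=\{(z,y)\in W\oplus\ell^2Q:\ fz=dy\},$$
$$K'_k=\{(y,w)\in(\ker d\cap\ell^2q_k)\oplus\ell^2E_{n+2}:\ gy=\partial w\}.$$

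Put $K_k=K\cap(\ell^2p\oplus\ell^2q_k)$. By (F1) and (L5), $\pi(K)$ is dense in $W$. So if the defect is less than $\varepsilon$, then (2.1) gives
$$\operatorname{rk}(\pi|K_k)>\dim Z_n(E)-\varepsilon\quad\text{for large }k.\tag{4.1}$$
By (F2), $\pi(K_k)\subset\operatorname{im}\partial_{n+1}$. This proves the following.

**Lemma 4.2.** *If $E$ has filling data of arbitrarily small defect in every degree, then $E$ is $L^2$-acyclic.* ∎

The next estimate is the main step. Its error term does not involve the norms of $f$, $g$ or $h$.

**Proposition 4.3.** *Let $E$ be bounded and $L^2$-acyclic, with a filling datum in degree $n$ of defect less than $\varepsilon$. For all large $k$,*
$$\Phi(K'_k)\le\Phi(K)+\mathsf L(\partial_{n+2})-\mathsf L(\partial_{n+1})+\varepsilon\big(1+\log^+\|\partial_{n+1}\|\big).$$

*Proof.* By (3.3) and (L4a), all large $k$ satisfy (4.1) and
$$\Phi(K_k)\le\Phi(K)+\varepsilon.\tag{4.2}$$
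Fix such a $k$. Put $u(z,y)=hz+gy$, so that $\partial u=\pi$ on $K_k$. The kernel of $\pi|K_k$ is $W'=\ker d\cap\ell^2q_k$, and $u(W')\subset Z_{n+1}$. Consider
$$T=(u,-\partial):K_k\oplus\ell^2E_{n+2}\longrightarrow\ell^2E_{n+1},$$
which is the restriction of a bounded map. It is upper triangular for the decompositions
$$(W'\oplus\ell^2E_{n+2})\oplus(K_k\ominus W')\longrightarrow Z_{n+1}\oplus Z_{n+1}^\perp .$$
The first diagonal block is $T_0=(g,-\partial)$, which has dense image by acyclicity. The second diagonal block $\psi$ satisfies $\partial\psi=\pi$, so it is injective. Thus $\ker T=K'_k$. By (3.2) and (L2),
$$\eta(K'_k)\le\eta(K_k)+\mathsf L(T_0)+\mathsf L(\psi).$$
By (L5), $\mathsf L(T_0)+\mathsf L(\pi|K'_k)=\mathsf L(\partial_{n+2})$. Therefore
$$\Phi(K'_k)\le\eta(K_k)+\mathsf L(\partial_{n+2})+\mathsf L(\psi).\tag{4.3}$$

Acyclicity gives $\dim Z_{n+1}^\perp=\dim Z_n$. By (4.1), the subspace $I=\overline{\operatorname{im}\psi}$ has codimension less than $\varepsilon$ in $Z_{n+1}^\perp$. Hence (L1) and (L3) give
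$$\mathsf L(\psi)=\mathsf L(\pi|K_k)-\mathsf L(\partial_{n+1}|I)\le\mathsf L(\pi|K_k)-\mathsf L(\partial_{n+1})+\varepsilon\log^+\|\partial_{n+1}\|.$$
Insert this in (4.3) and use (4.2). ∎

**Lemma 4.4.** *Let $E,F$ be bounded complexes, with chain maps $f:E\to F$ and $g:F\to E$ and a homotopy $1-gf=\partial h+h\partial$. Assume either that*

- *(a) $F$ is $L^2$-acyclic, or that*
- *(b) $E$ is $L^2$-acyclic and $f$ is bounded.*

*Let $f,h$ be bounded on $p\subset E_n$, and let $g$ be bounded on $q_k\uparrow F_{n+1}$. Together with $d=\partial^F_{n+1}$, these form a filling datum for $E$.*

*Proof.* For finite chains we have
$$z-\partial(hz+gy)=g(fz-dy)+h\partial z.$$
Lemma 2.2, applied to the bounded map $(z,y)\mapsto(fz-dy,\partial z)$ on $p\sqcup q_k$, gives (F2).

In case (a), Lemma 2.2 and $\partial f=f\partial$ give $f(W)\subset Z_n(F)=\overline{\operatorname{im}d}$. In case (b), continuity gives $f(Z_n(E))\subset\overline{\operatorname{im}(f\partial)}\subset\overline{\operatorname{im}d}$. This proves (F1). ∎

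**Theorem 4.5.** *Let $C$ and $D$ be bounded complexes that are homotopy equivalent through possibly unbounded maps. If one is $L^2$-acyclic, then so is the other, and $\rho(C)=\rho(D)$.*

*Proof.* The first assertion follows from Lemmas 2.1, 4.4(a) and 4.2.

Put $E^{(n)}=D$ for even $n$ and $E^{(n)}=C$ for odd $n$, with differential $\partial^{(n)}$. Let $\varphi^{(n)}:E^{(n)}\to E^{(n+1)}$ be the given equivalences, and let $h^{(n)}$ be the given homotopy between $1$ and $\varphi^{(n+1)}\varphi^{(n)}$. Let $c$ be the maximum of $1+\log^+\|\partial\|$ over the differentials of $C$ and $D$.

Fix $\varepsilon>0$. For $n\ge-1$ we construct sets $p_n\subset E^{(n)}_n$, with complement of measure less than $\varepsilon$, on which $\varphi^{(n)}$ and $h^{(n)}$ are bounded. Put
$$K^{(n)}=\Big\{(z,y)\in\big(Z_n(E^{(n)})\cap\ell^2p_n\big)\oplus\ell^2E^{(n+1)}_{n+1}:\ \varphi^{(n)}z=\partial y\Big\}.$$
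Start with $p_{-1}=\emptyset$. Then $K^{(-1)}=0\oplus\ell^2D_0$, so $\Phi(K^{(-1)})=0$.

Given $p_n$, choose $q_k\uparrow E^{(n+1)}_{n+1}$ on which $\varphi^{(n+1)}$ and $h^{(n+1)}$ are bounded. Lemma 4.4(a) gives a filling datum for $E^{(n)}$ in degree $n$, whose space $K$ is $K^{(n)}$. Set $p_{n+1}=q_k$, with $k$ so large that its complement has measure less than $\varepsilon$ and Proposition 4.3 applies. Since $E^{(n+2)}=E^{(n)}$, the space $K'_k$ is exactly $K^{(n+1)}$. Thus
$$\Phi(K^{(n+1)})\le\Phi(K^{(n)})+\mathsf L(\partial^{(n)}_{n+2})-\mathsf L(\partial^{(n)}_{n+1})+c\varepsilon.$$

Choose $N$ such that both complexes vanish in degrees at least $N$. Then $\Phi(K^{(N)})=0$. Sum the inequalities over $-1\le n<N$. The determinant terms with odd $n$ add up to $\rho(C)$, and those with even $n$ add up to $-\rho(D)$. We obtain
$$0\le\rho(C)-\rho(D)+(N+1)c\varepsilon.$$
Let $\varepsilon\to0$, and then exchange $C$ and $D$. ∎

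**Theorem 4.6.** *Let $E$ be a bounded complex and let $b_n\ge0$. Suppose that in each degree $n\ge0$ there are filling data of arbitrarily small defect and weight at most $b_n$. Then $E$ is $L^2$-acyclic and*
$$-\sum_{n\text{ odd}}b_n\le\rho(E)\le\sum_{n\text{ even}}b_n.$$

*Proof.* Acyclicity is Lemma 4.2. For a datum in degree $n$, (3.2), (3.3) and (L5) give
$$\Phi(K)\le\eta(Z_n)+\mathsf L\big((f,-d)|W\oplus\ell^2Q\big)+\mathsf L(\pi|K)=\eta(Z_n)+\mathsf L(d).$$
Since $K'_k\cap\ker\pi=0\oplus Z_{n+2}$, (3.2) also gives $\eta(Z_{n+2})\le\Phi(K'_k)$. Apply Proposition 4.3 and let the defect tend to zero:
$$\eta(Z_{n+2})\le\eta(Z_n)+b_n+\mathsf L(\partial_{n+2})-\mathsf L(\partial_{n+1}).$$
We have $\eta(Z_0)=0$, $\eta(Z_1)\le\mathsf L(\partial_1)$, and $\eta(Z_n)=0$ for large $n$. Summing over even $n$ gives the upper bound. Summing over odd $n$ gives the lower bound. ∎

## 5. Measure equivalence and hyperbolic volume

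*Proof of Theorem A.* Let $\mathcal R_G$ and $\mathcal R_H$ be the orbit relations. Choose a Borel retraction $X\to U$ that preserves orbits. Composing with it turns a cell space over $\mathcal R_G$ into one over $(\mathcal R_G|_U,\mu|_U)$. This changes neither the relation on the cell space nor, by invariance of $\mu$, its measure. Conversely, a cell space over $U$ is also one over $X$.

By (2.2), (Det) therefore holds for $\mathcal R_G$ if and only if it holds for $\mathcal R_G|_U$. The same applies to $H$. So all the relations involved satisfy (Det).

Finite classifying spaces of $G$ and $H$ now give two bounded resolutions over the single relation $\mathcal R_G|_U\cong\mathcal R_H|_V$. With the normalized measure, their torsions are $\rho^{(2)}(G)/\mu(U)$ and $\rho^{(2)}(H)/\nu(V)$. The resolutions are homotopy equivalent by Lemma 2.3, so Theorem 4.5 applies. ∎

*Proof of Corollary B.* By [Ag] and [Wi], $M$ has a finite regular cover that fibres over the circle. The fibre group is free, or is an extension of $\mathbb Z$ by a free normal subgroup. By (K1) and repeated use of (K2), every free action of $\pi_1M$ satisfies (Det). Moreover $\pi_1M$ is $L^2$-acyclic and $\rho^{(2)}(\pi_1M)=-\operatorname{vol}(M)/(6\pi)$ by [LS], and likewise for $N$. Theorem A gives part 1.

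For part 2, we may assume $t\le1$ by symmetry. Popa and Vaes [PV] proved that, for a free ergodic action of such a rank one lattice, $L^\infty(X)$ is the unique Cartan subalgebra of the crossed product up to unitary conjugacy. By [FM], the isomorphism therefore yields $\mathcal R_{\pi_1M}\cong\mathcal R_{\pi_1N}|_V$ with $\nu(V)=t$. Apply Theorem A with $U=X$. ∎

## 6. Lattices

We do not know whether the natural coupling of two lattices satisfies (Det). We avoid it by using a Poisson process, which restricts to a Bernoulli shift of each lattice. Poisson processes are used in a similar way for cost in [AM].

*Proof of Theorem C.* Let $\mathcal X$ be the CAT(0) space, fix $o\in\mathcal X$, and let $m$ be a Haar measure on $\mathbf G$. Since $\Gamma$ is $L^2$-acyclic, it is infinite. Hence $\mathbf G$ is noncompact and $\Lambda$ is infinite too.

**An invariant random complex.** Let $\omega$ be a Poisson process on $\mathbf G\times[0,\infty)$ with intensity $m\times\mathrm{Leb}$. The *position* of a point $(a,t)$ is $ao$, and its *round* is $\lfloor t\rfloor$. Proceed through the rounds in order. Accept a point if its position has distance at least $1$ from the positions of all other points of its round and of all previously accepted points.

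Fix $a\in\mathbf G$. Consider the event that a given round has exactly one point with position in $B(ao,2)$, and that this position lies in $B(ao,1)$. By properness and continuity, these events have the same positive probability for all rounds. They are independent, so almost surely one of them occurs. When it does, either that point is accepted or an earlier accepted position lies in $B(ao,2)$.

Apply this to a countable dense subset of $\mathbf G$ and use cocompactness. We obtain a constant $r$ such that, almost surely, the open $r$-balls about the accepted positions cover $\mathcal X$.

Let $\Sigma_\omega$ be the nerve of this cover. Balls are convex, so $\Sigma_\omega$ is contractible by the nerve theorem. Its vertex degrees are bounded by the maximal size of a $1$-separated subset of $B(o,2r)$, which is finite. Order the vertices by their labels $t$, which are almost surely distinct. The whole construction is $\mathbf G$-equivariant.

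**Its spectral measures.** Fix $n$ and a Borel set $I\subset[0,\infty)$. For Borel $B\subset\mathbf G$, consider
$$\mathbb E\sum_\sigma\big\langle\mathbf 1_I(|\partial_n|)\sigma,\sigma\big\rangle,$$
where the sum runs over the $n$-simplices of $\Sigma_\omega$ with first vertex in $B\times[0,\infty)$. As a function of $B$, this is a left-invariant measure that is finite on compact sets. It therefore equals $\kappa_n(I)\,m(B)$ for a finite measure $\kappa_n$ that does not depend on any lattice.

**Restriction to a lattice.** Let $\mathcal F$ be a Borel fundamental domain for $\Gamma\backslash\mathbf G$. The restrictions of $\omega$ to the sets $\gamma\mathcal F\times[0,\infty)$ are independent and, after translation, identically distributed. Hence $\Gamma$ acts on the underlying probability space as a nontrivial Bernoulli shift. This action is free and satisfies (Det) by (K1).

The simplices with first vertex in $\mathcal F\times[0,\infty)$ form a fundamental domain for the family $\Sigma_\omega$. By Section 2.3 we obtain a bounded resolution $E^\Gamma$. The spectral measure of its $n$-th differential is $m(\mathcal F)\kappa_n$.

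The same holds for $\Lambda$. So $E^\Gamma$ and $E^\Lambda$ have the same spectral measures after division by the covolumes. These measures determine both $L^2$-acyclicity and torsion. By Lemma 2.3 and Theorem 4.5, $E^\Gamma$ is $L^2$-acyclic and $\rho(E^\Gamma)=\rho^{(2)}(\Gamma)$. Therefore $E^\Lambda$ is $L^2$-acyclic, and a second application of these results proves part 1.

For part 2, take $\mathbf G=\operatorname{Isom}(\mathcal X)$. Its torsion-free lattices are of type F [BGS]. They are finitely generated and linear, hence residually finite and sofic. There is a torsion-free cocompact lattice [Bo]. When $\delta(\mathcal X)>0$, that lattice is $L^2$-acyclic and satisfies the stated formula, by [Ol] and the equality of analytic and cellular torsion [BFKM]; see [Lü, Theorem 5.12]. Now apply part 1. ∎

## 7. Amenable subgroups

*Proof of Theorem D.* We first justify the last sentence of the theorem. If $A$ is an infinite amenable commensurated subgroup, use the contractible complex given by the simplicial set $n\mapsto(G/A)^{n+1}$. Its cell stabilizers are finite intersections of conjugates of $A$, so they are infinite and amenable. This covers normal subgroups. An amenable subnormal subgroup lies in the amenable radical of $G$, because amenable radicals are characteristic.

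Now fix a free action $G\curvearrowright X$ satisfying (Det). For sofic $G$, take a Bernoulli shift. Let $E$ be the bounded resolution given by a finite classifying space. By Theorem 4.6, it suffices to construct filling data of weight zero and arbitrarily small defect.

**A second resolution.** We use a measurable version of Wall's construction [Wa]. Write the cellular chains of the given $G$-CW complex as $B_n=\bigoplus_{i\in I_n}\mathbb Z[G/A_i]$. Put $V_n=\mathbb Z[G\times I_n]$, and let $\theta:V_n\to B_n$ be the natural surjection. Choose $\mathbb ZG$-homomorphisms $\alpha:V_n\to V_{n-1}$ lifting the differentials of $B$. We regard $V_n$ as a constant family, with cell space $X\times I_n$.

By [CFW], the orbits of $A_i$ on $X$ are those of a single Borel automorphism $T_i$. It is aperiodic because $A_i$ is infinite. For $x\in X$, define a permutation $t_x$ of $G\times I_n$ by
$$t_x(\gamma,i)=(\gamma',i),\qquad\text{where }\ \gamma'^{-1}x=T_i(\gamma^{-1}x).$$
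This family is equivariant. The cycles of $t_x$ are exactly the infinite sets $\gamma A_i\times\{i\}$. So for $s=t-1$, the sequence
$$0\to V_n\xrightarrow{\ s\ }V_n\xrightarrow{\ \theta\ }B_n\to0$$
is exact for each $x$.

On the cell space, $t$ is the permutation $(x,i)\mapsto(T_ix,i)$. For finite $J\subset I_n$, it acts on $\ell^2(X\times J)$ as a unitary with $\tau(t^j)=0$ for $j\ne0$. Its spectral measure is therefore a multiple of Haar measure on the circle. Consequently $s$ is injective with dense image on $\ell^2(X\times J)$, and
$$\mathsf L\big(s|\ell^2(X\times J)\big)=\#J\int_0^1\log|e^{2\pi iu}-1|\,du=0.\tag{7.1}$$

Since $\theta\alpha s=0$ and $\theta\alpha^2=0$, there are unique maps $\beta$ and $\kappa$ with $\alpha s=s\beta$ and $\alpha^2=s\kappa$. Define
$$F_n=V_n\oplus V_{n-1},\qquad\partial(v,e)=(\alpha v+se,\,-\kappa v-\beta e).$$
The first component of $\partial^2$ vanishes by the definitions of $\beta$ and $\kappa$. The second vanishes after composing with the injective map $s$. So $F$ is a complex.

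For each $x$, the formula $(v,e)\mapsto\theta v$ defines a surjective chain map onto $B$. Its kernel is acyclic. Indeed, if $(sv,e)$ is a cycle, then $(sv,e)-\partial(0,v)$ is a cycle of the form $(0,e')$, and $se'=0$ forces $e'=0$. Hence $F$ is a resolution, in general not bounded.

**Filling data.** Lemma 2.3 gives chain maps $\varphi=(f,f'):E\to F$ and $\chi:F\to E$, and a homotopy $1-\chi\varphi=\partial h+h\partial$.

Fix $n$. By Lemma 2.1, there are a set $p\subset E_n$ with arbitrarily small complement and finite sets $J\subset I_n$, $J'\subset I_{n-1}$ such that
$$h:p\to E_{n+1},\qquad f:p\to X\times J,\qquad f':p\to X\times J'$$
are bounded. Put $P=Q=X\times J$, $d=s$ and $g(y)=\chi(0,y)$. Choose $q_k\uparrow Q$ on which $g$ is bounded and $\beta$ is a bounded map into $X\times J'_k$, for some finite $J'_k\supset J'$.

The weight is zero by (7.1), and (F1) holds because $d$ has dense image. To prove (F2), consider the bounded maps on $p\sqcup q_k$ given by
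$$r=fz-sy,\qquad r'=f'z+\beta y.$$
Then $(r,r')=\varphi z-\partial(0,y)$. Applying $\partial$ and $\chi$ to this equation gives the identities of maps
$$sr'=f\partial z-\alpha r,\qquad z-\partial(hz+gy)=\chi(r,r')+h\partial z.$$
Suppose that $z\in\ell^2p$ and $y\in\ell^2q_k$ satisfy $\partial z=0$ and $r=0$. By Lemma 2.2 and the first identity, $sr'=0$. Since $s$ is injective on $\ell^2(X\times J'_k)$, we get $r'=0$. By Lemma 2.2 and the second identity, $z=\partial(hz+gy)$. This is (F2). ∎

## 8. Integral simplicial volume

We factor Poincaré duality through the faces of a fundamental cycle. This idea goes back to Gromov. It is used for $L^2$-Betti numbers in [Sc] and for homology growth in [FLPS] and [LLMSU].

*Proof of Theorem E.* Let $z=\sum_ja_j\otimes\sigma_j$ be a fundamental cycle, where $a_j\in L^\infty(X,\mathbb Z)$ and the singular simplices $\sigma_j$ of $\widetilde M$ lie in distinct $G$-orbits. Its norm is $|z|_1=\sum_j\int|a_j|\,d\mu$. It defines an equivariant family of locally finite cycles
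$$z_x=\sum_{j}\sum_{\gamma\in G}a_j(\gamma^{-1}x)\,\gamma\sigma_j.$$
The simplices occurring in $z_x$, together with all their faces, form an equivariant family of augmented complexes. Let $F$ be the corresponding complex of cell spaces. It is bounded, since only finitely many $G$-orbits of simplices are involved. Counting faces gives
$$|F_k|\le\binom{m+1}{k+1}|z|_1.\tag{8.1}$$

Let $k\ge1$ and put $c=k+1$. The columns of $\partial^F_k$ have $\ell^1$-norm at most $c$, so its spectral measure has mass $|F_k|$ and second moment at most $c^2|F_k|$. We have
$$\log\lambda\le\log c-\frac12+\frac{\lambda^2}{2c^2},$$
and the right side is positive on $[0,\infty)$. Integrating gives
$$\mathsf L(\partial^F_k)\le|F_k|\log(k+1).\tag{8.2}$$

Triangulate $M$, and let $E_k=C_c^{m-k}(\widetilde M)$ be the finitely supported simplicial cochains. By Poincaré duality, $E$ is a finite free $\mathbb ZG$-resolution of $\mathbb Z$. Its augmentation is evaluation on the lifted simplicial fundamental cycle $\tilde z_0$. By Lemma 2.3 and Theorem 4.5, the associated bounded complex is $L^2$-acyclic and $\rho(E)=\rho^{(2)}(G)$.

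Choose an augmentation-preserving $\mathbb ZG$-chain equivalence $\psi$ from singular to simplicial chains on $\widetilde M$. Define
$$f_x(u)=\pm(u\circ\psi)\cap z_x,$$
with the usual signs that make it a chain map. For a fixed $u$ and a fixed singular simplex $\sigma$, only finitely many $\gamma$ satisfy $u(\psi(\gamma\sigma))\ne0$. Hence $f$ is a bounded chain map $E\to F$.

This map preserves augmentations. Indeed, for $u\in E_0$ the cochain $u\circ\psi$ is a cocycle, and $z_x-\tilde z_0$ is the boundary of a chain supported on finitely many orbits. So
$$\langle u\circ\psi,z_x\rangle=\langle u\circ\psi,\tilde z_0\rangle=\langle u,\tilde z_0\rangle.$$

By Lemma 2.3, there is a chain map $g:F\to E$ with $gf\simeq1$. Lemmas 2.1 and 4.4(b) give filling data in degree $n$ of arbitrarily small defect and weight $\mathsf L(\partial^F_{n+1})$. The sum of $\binom{m+1}{k+1}$ over $k$ of one parity is at most $2^m$. Theorem 4.6, (8.1) and (8.2) therefore give
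$$|\rho^{(2)}(G)|\le2^m\log(m+1)\,|z|_1.$$
Take the infimum over $z$.

If $G$ is residually finite, its action on the profinite completion $\widehat G$ is free. It is sofic, being approximated by the actions on finite quotients. Finally, $\|M\|^{\widehat G}=\|M\|^\infty_{\mathbb Z}$ by [FLPS, Theorem 2.6]. ∎

An open cover of $M$ is *amenable* if the fundamental group of each component of each member has amenable image in $\pi_1M$.

**Corollary 8.1.** *Let $M$ be a closed connected oriented aspherical smooth $m$-manifold with sofic fundamental group. If $M$ has an amenable open cover of multiplicity at most $m$, then $\pi_1M$ is $L^2$-acyclic and $\rho^{(2)}(\pi_1M)=0$. In particular, this holds if $M$ has minimal volume zero.*

*Proof.* By [LMS, Theorem 1.2], such a cover implies $\|M\|^X=0$ for every free action. It follows that $\pi_1M$ is $L^2$-acyclic [Sc, Corollary 5.28]. Apply Theorem E to a Bernoulli shift. Manifolds of sufficiently small minimal volume admit such a cover by [Gr, §3.4]. ∎
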